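\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\X{\mathcal{X}}
\def\A{\mathcal{A}}
\def\Ric{\operatorname{Ric}}
\def\dist{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title[Immersed spheres of constant mean curvature]
{\bf Immersed Spheres of Constant Mean Curvature\\ in Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Riemannian three-manifold with $\Ric>-H^2/2$, where $H>0$, contains an immersed two-sphere of constant mean curvature $H$ and Morse index one. The curvature bound is sharp. In particular, the Rosenberg--Smith conjecture on positively curved three-spheres, which fails for embeddings, is true for immersions. Earlier min-max results gave spheres that might have branch points, and required a finite fundamental group. We show that the curvature bound prevents Sacks--Uhlenbeck approximations of mountain pass type from blowing up, and prevents their limit from branching. The same conclusion holds for a class of prescribed mean curvature functions.
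\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a closed connected Riemannian three-manifold, regarded as a submanifold of some $\R^K$, and let $h$ be a smooth positive function on $N$. After passing to a double cover we may take $N$ to be oriented. We write $(S^2,g_0)$ for the unit sphere, and $(x,y)$ for oriented conformal coordinates on it. The energy and the area of $u\in W^{1,2}(S^2,N)$ are
$$E(u)=\frac12\int_{S^2}|\nabla u|^2,\qquad \A(u)=\int_{S^2}|u_x\times u_y|\,dxdy.$$
One has $\A\le E$, with equality for conformal maps. A nonconstant smooth solution $u:S^2\to N$ of
\begin{equation}\label{eq}
\nabla_xu_x+\nabla_yu_y=-h(u)\,u_x\times u_y
\end{equation}
will be called an \emph{$h$-sphere}. Such a map is conformal. Outside a finite set of branch points it is an immersion whose mean curvature, the sum of the principal curvatures, equals $h$. The $h$-spheres are the nonconstant critical points of $F=E-V$, where $V$ is the enclosed volume weighted by $h$ (see Section 2.1).\medskip

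Since $F$ lacks compactness, one follows Sacks and Uhlenbeck \cite{SU} and works with
$$F_\alpha=E_\alpha-V,\qquad E_\alpha(u)=\frac12\int_{S^2}\big\{(1+|\nabla u|^2)^\alpha-1\big\},\qquad \alpha>1.$$
Three difficulties appear as $\alpha\to1$. A bound for $F_\alpha$ gives no bound for the energy. A sequence of bounded energy may split into bubbles and necks. Finally, the limit may have branch points. In dimension three one cannot expect to remove these by a generic perturbation, because simple branch points persist (compare \cite{BT}).\medskip

Let us review what is known when $h$ is a constant $H$. For very large $H$ there are small embedded spheres \cite{Ye,PX}. For $H=0$, every Riemannian three-sphere contains an embedded sphere by the theorem of Simon and Smith \cite{Sm}. The homogeneous case was settled by Meeks, Mira, P\'erez and Ros \cite{MMPR}. The min-max theory of Zhou and Zhu \cite{ZZ} gives a closed surface for every $H$, but does not prescribe its genus.

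Rosenberg and Smith \cite{RS} conjectured that a three-sphere of positive sectional curvature contains an embedded sphere of mean curvature $H$ for every $H$. As explained in \cite{CZ}, certain Berger spheres \cite{To,MMPR} show that embeddedness has to be given up. Cheng and Zhou \cite{CZ} proved that every Riemannian three-sphere contains a \emph{branched} $H$-sphere for almost every $H$, and for every $H$ such that $\Ric>-H^2/2$. Gao and Zhu \cite{GZ1} obtained branched spheres with prescribed mean curvature in manifolds with finite fundamental group. To our knowledge, two questions have remained open.\medskip

The first is whether the branch points can be avoided, that is, whether the Rosenberg--Smith conjecture holds for immersions.\medskip

The second is whether the bound on the Ricci curvature is enough by itself, with no assumption on the topology of $N$.\medskip

We answer both questions affirmatively. We start from an idea of Li, Liu and Wang \cite{LLW}. For $\alpha$-harmonic maps into a target of positive Ricci curvature, they transplanted destabilizing vector fields from separate pieces of a limiting neck back to the sequence. These fields have disjoint supports, so an index bound limits the length of the neck. In our problem a mountain pass has room for only one direction of descent, and the Ricci bound makes every sphere use it up. This leaves no room for a bubble. It also leaves no room for a branch point, although the descent at a branch point is not detected by the second variation.

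To state the results, put
$$\kappa(h)=\min_{p\in N,\ \theta\in T_pN,\ |\theta|=1}\Big\{\Ric(\theta,\theta)+\frac12h(p)^2-|\nabla h|(p)\Big\}.$$
We call a critical point $u$ of $F_\alpha$ \emph{essential} if it is a local minimum, or if each of its neighborhoods meets at least two path components of $\{F_\alpha<F_\alpha(u)\}$. This is the kind of critical point produced by a mountain pass (compare \cite{Ho,PS}).

\begin{thm}\label{main1}
Suppose that $\kappa(h)>0$. Let $\alpha_k\searrow1$, and let $u_k$ be nonconstant essential critical points of $F_{\alpha_k}$ such that
\begin{equation}\label{bounds}
E_{\alpha_k}(u_k)\le C,\qquad(\alpha_k-1)\int_{S^2}(1+|\nabla u_k|^2)^{\alpha_k}\log(1+|\nabla u_k|^2)\to0 .
\end{equation}
Then a subsequence converges in $C^1(S^2)$ to an $h$-sphere which has no branch points and has Morse index one.
\end{thm}

The Morse index refers to the Jacobi operator, without a volume constraint. Our main result is the following.

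\begin{thm}\label{main2}
Let $(N,g)$ be a closed Riemannian three-manifold.
\begin{enumerate}
\item If $H>0$ and $\Ric>-\frac{H^2}{2}g$, then there is a smooth immersion $S^2\to N$ with constant mean curvature $H$ and Morse index one. In particular, if $\Ric\ge0$, such an immersion exists for every $H>0$.
\item More generally, let $h$ be a smooth positive function with $\kappa(th)>0$ for all $t\ge1$. Then there is a smooth immersion $S^2\to N$ with mean curvature $h$, Morse index one, and area at most $8\pi/\kappa(h)$.
\end{enumerate}
\end{thm}

\begin{rem}
The curvature bound in (1) is sharp. A closed hyperbolic manifold has $\Ric=-2g$ and contains no $H$-sphere with $H\le2$. Indeed, if $r$ is the distance from a point of $\mathbb H^3$, a lift $u$ would satisfy $\Delta\cosh r(u)\ge(\cosh r-\sinh r)|\nabla u|^2$, and so be constant. The area bound is attained by geodesic spheres in space forms. Applied to a flat torus, part (2) gives an immersed sphere in $\R^3$ for every triply periodic $h>0$ with $|\nabla h|<h^2/2$. We do not address existence for every $H$ on a three-sphere with no curvature assumption.
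\end{rem}

\begin{rem}
The surgery that we use at a branch point is due to Osserman \cite{Os}, and was extended to minimizing $H$-surfaces by Gulliver \cite{Gu} and Alt \cite{Alt}. The principle that a non-minimizing point of a min-max hypersurface counts like a unit of index appears in the work of Chodosh, Liokumovich and Spolaor \cite{CLS}. We obtain \eqref{bounds} from Struwe's monotonicity method \cite{St}, as in \cite{CZ,La}. Topological assumptions are replaced by a continuity argument, in which each sphere supplies the mountain pass for slightly smaller mean curvature.
\end{rem}

\section{The Proof of Theorem \ref{main1}}

We first show that blow-up would create two negative directions. The limit then separates a sublevel set of the area functional, and we show that a branch point would allow a path to go around it. We begin with the variational setting and some known results.

\subsection{The enclosed volume and the perturbed functional}

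Let $\Pi$ be the nearest point projection onto $N$, and put $\omega=h\,d\mathrm{vol}_g$ and $m=\int_N\omega$. If $u:S^2\to N$ is smooth and null-homotopic, the integrals $\int_{B^3}U^*\omega$ over the extensions $U$ of $u$ define a class in $\R/m\mathbb Z$. The classes of two uniformly close maps $u,u'$ differ by the integral of $\omega$ over the homotopy $\Pi((1-s)u+su')$. Hence the class extends continuously to null-homotopic maps in $C^0\cap W^{1,2}$.

Let $\X$ be the space of pairs consisting of such a map $u$ and a real number $V$ in its class (compare \cite{CZ}). It is a covering space of the space of null-homotopic maps in $C^0\cap W^{1,2}$. We denote its points simply by $u$, and we always lift deformations continuously. Deck transformations change $V$ by constants, so a convergent sequence of maps may be assumed to converge in $\X$. We use the following elementary facts.
\begin{itemize}
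\item For nearby points, $|V(u)-V(u')|\le C\|u-u'\|_{C^0}(E(u)+E(u'))$.
\item $V$ is constant along $v\circ\varphi_s$, if $v:S^2\to N$ is smooth and $\varphi_s$ is a path of smooth self-maps of $S^2$.
\item If a deformation is supported in a disk $D$ and maps $D$ into an open set where $\omega=d\beta$, then $V(u)-\int_Du^*\beta$ is constant along it.
\item The changes of $V$ caused by deformations with disjoint supports add up.
\end{itemize}
Besides $F$ we consider $G=\A-V$. Both are continuous on $\X$, and $G\le F\le F_\alpha$. The domain of $F_\alpha$ is the complete Finsler manifold $\X_\alpha\subset\X$ of maps of class $W^{1,2\alpha}$. Its critical points satisfy
\begin{equation}\label{eqalpha}
\Delta u+(\alpha-1)\frac{\langle\nabla|\nabla u|^2,\nabla u\rangle}{1+|\nabla u|^2}
=\mathrm{II}(\nabla u,\nabla u)-\frac{h(u)\,u_1\times u_2}{\alpha(1+|\nabla u|^2)^{\alpha-1}},
\end{equation}
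where $\mathrm{II}$ is the second fundamental form of $N\subset\R^K$ and $u_1,u_2$ are the derivatives along an oriented orthonormal frame.

\begin{lem}\label{known}
There are $\alpha_0>1$ and $\epsilon_0>0$ such that the following hold for $1<\alpha\le\alpha_0$.
\begin{enumerate}
\item $F_\alpha$ is of class $C^2$ and its critical points are smooth. A Palais--Smale sequence with bounded $E_\alpha$ has a convergent subsequence.
\item If a critical point has energy less than $\epsilon_0$ on a disk of radius at most $1$, then, after rescaling to the unit disk $D$,
$$\|\nabla u\|_{W^{1,4}(D_{1/2})}\le C\|\nabla u\|_{L^2(D)},$$
with $C$ independent of $\alpha$. A nonconstant critical point has $E\ge\epsilon_0$.
\item A solution of \eqref{eq} with finite energy on a punctured disk extends smoothly to the disk.
\end{enumerate}
\end{lem}

For $h=0$, parts (1) and (2) are in \cite[Sections 2 and 3]{SU}. The proofs apply here because the new term in \eqref{eqalpha} is smooth and bounded by $C|\nabla u|^2$. In the Palais--Smale argument this term is paired with test fields that tend to zero uniformly. See also \cite{GZ1}. In (3) the map is a weak solution on the whole disk, so it is regular by \cite{Ri}.

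We also need the local description of a branch point, due to Gulliver \cite[Sections 2 and 3]{Gu}; see also \cite[Section 1]{MW}.

\begin{lem}\label{normal}
Let $p$ be a branch point of an $h$-sphere $u$. There are an integer $q\ge2$, a smooth chart of $N$ at $u(p)$ with values in $\C\times\R$, and an oriented $C^1$ coordinate $w$ centered at $p$, in which
$$u=(w^q,f(w)),\qquad |\nabla f|=o(|w|^{q-1}).$$
If $\zeta^q=1$, then $\Phi_\zeta(w)=f(w)-f(\zeta w)$ either vanishes near $0$ or satisfies
\begin{equation}\label{expansion}
\Phi_\zeta=\operatorname{Re}(aw^n)+o(|w|^n),\qquad\nabla\Phi_\zeta=\nabla\operatorname{Re}(aw^n)+o(|w|^{n-1})
\end{equation}
for some $a\ne0$ and some integer $n>q$.
\end{lem}

We call $p$ a \emph{true} branch point if \eqref{expansion} holds for some $\zeta$.

The next lemma passes from area to energy. The argument is the one used in \cite{CM}, with attention to the endpoints.

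\begin{lem}\label{uniform}
(1) Let $a,b\in\X$ be smooth, with $F(a),F(b)<\ell$. If they are joined by a path in $\{G<\ell\}$, then they are joined by a $C^\infty$-continuous path in $\{F<\ell\}$.

(2) For every smooth $a\in\X$ and every $\epsilon>0$ there is a path, along which $\A$ and $V$ are constant, from $a$ to a smooth $a'$ with $E(a')<\A(a)+\epsilon$.
\end{lem}

\begin{proof}
(1) By mollifying and projecting, we may assume that the given path $v_s$ is continuous in $C^\infty$. Put $\gamma_s=v_s^*g+\delta g_0$. The energy of $v_s$ with respect to $\gamma_s$ is at most the area of $\gamma_s$, which tends to $\A(v_s)$ uniformly as $\delta\to0$. Fix $\delta$ so small that $E(v_s,\gamma_s)-V(v_s)<\ell$ for all $s$.

At the endpoint $a$ we insert the metrics $ra^*g+\delta g_0$, $0\le r\le1$. If $\mu_1\ge\mu_2$ are the eigenvalues of $a^*g$ relative to $g_0$, the corresponding energy of $a$ is
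$$\frac12\int_{S^2}\Big(\frac{\mu_1}{\tau}+\mu_2\tau\Big),\qquad\tau^2=\frac{r\mu_1+\delta}{r\mu_2+\delta}.$$
Since $\tau\ge1$ and $\mu_2\tau^2\le\mu_1$, this is at most $E(a)$. We do the same at $b$.

We now have a path of pairs $(v_s,\gamma_s)$ with $E(v_s,\gamma_s)-V(v_s)<\ell$, whose metrics begin and end at $\delta g_0$. Let $\Psi_s:(S^2,g_0)\to(S^2,\gamma_s)$ be the orientation preserving conformal diffeomorphism fixing three given points. It depends continuously on $s$ in $C^\infty$ \cite{AB,ES}, and is the identity at both ends. The path $v_s\circ\Psi_s$ has the required properties.

(2) Compose $a$ with the diffeomorphisms associated with the metrics $ra^*g+\delta g_0$, for $\delta$ small.
\end{proof}

\subsection{The index of an $h$-sphere}

Let $u$ be an $h$-sphere with branch set $B$. Outside $B$ it has a unit normal $\nu=u_x\times u_y/|u_x\times u_y|$ and a second fundamental form $A$. If $\xi$ is a smooth section of $u^*TN$ supported outside $B$, the second variation of $G$ along $\xi$ is $Q(\langle\xi,\nu\rangle)$, where
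$$Q(\psi)=\int\big(|\nabla\psi|^2-W\psi^2\big),\qquad W=|A|^2+\Ric(\nu,\nu)+\partial_\nu h,$$
and the integral is taken in the induced metric. Since $|A|^2\ge h^2/2$, we have
\begin{equation}\label{W}
W\ge\kappa(h).
\end{equation}
For the rest of this section we assume $\kappa(h)>0$. The passage from $Q$ to $\delta^2F$ in the following lemma is that of \cite{EM,CZ}.

\begin{lem}\label{unstable}
Let $u$ be an $h$-sphere and let $Z\supset B$ be finite. There are a smooth function $\psi$ and a smooth section $\xi$, both supported outside $Z$, with $Q(\psi)<0$ and $\delta^2F(u)(\xi,\xi)<0$.
\end{lem}

\begin{proof}
Points have zero capacity, and the Dirichlet integral is conformally invariant. By \eqref{W}, a logarithmic cutoff $\psi$ of the constant $1$ near $Z$ has $Q(\psi)<0$.

Put $v_t=\Pi(u+t\psi\nu)$. The operator that sends a vector field $X$ on $S^2$ to the trace-free part of $L_Xg_0$ is surjective, because $S^2$ has no nonzero holomorphic quadratic differentials. We can therefore choose $X$, with flow $\Psi_t$, so that the trace-free part of $(v_t\circ\Psi_t)^*g$ is $O(t^2)$. This $X$ is conformal near $B$, so $v_t\circ\Psi_t$ is conformal on a fixed neighborhood of $B$ for small $t$. On the rest of $S^2$ it is uniformly an immersion. Hence $E(v_t\circ\Psi_t)=\A(v_t)+O(t^4)$, and
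$$\frac{d^2}{dt^2}\Big|_{t=0}F(v_t\circ\Psi_t)=Q(\psi)<0.$$
As $u$ is critical, $\delta^2F(u)$ is negative on $\psi\nu+du(X)$. This form is continuous in $W^{1,2}$, so a second logarithmic cutoff near $Z$ gives $\xi$.
\end{proof}

A \emph{descent field} is a smooth section $\xi$, supported outside $B$, with $Q(\langle\xi,\nu\rangle)<0$. We say that $u\in\X$ is \emph{separating} if, for some descent field $\xi$ and all small $\rho>0$, the two points $\Pi(u\pm\rho\xi)$ lie in different path components of $\{G<G(u)\}\subset\X$. The same definition applies to any immersion of mean curvature $h$, conformal or not. It is invariant under orientation preserving diffeomorphisms of $S^2$.

\begin{lem}\label{indexone}
If $u$ is separating, then the defining property holds for every descent field, and $Q$ has index one.
\end{lem}

\begin{proof}
Let $\xi_s$ be a path of descent fields in a finite dimensional space. For small $\rho$, the paths $\Pi(u\pm\rho\xi_s)$ lie in $\{G<G(u)\}$. If $\xi$ and $\eta$ are descent fields, we may change the sign of $\eta$ so that their mixed second variation is nonpositive. The segment from $\xi$ to $\eta$ then consists of descent fields, which proves the first claim. If the index were at least two, some descent field could be joined to its negative through descent fields, contradicting the first claim.
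\end{proof}

\subsection{The index of the bubbles}

\begin{lem}\label{two}
If $u$ is an essential critical point of $F_\alpha$, then $\delta^2F_\alpha(u)$ is not negative definite on any two-dimensional space.
\end{lem}

\begin{proof}
Suppose that it is negative definite on a plane $Y$. Then $u$ is not a local minimum. Take a chart $Y\times Y'$ centered at $u$, and put $c=F_\alpha(u)$. For suitable small $\rho$ and $\rho'$, the function $F_\alpha$ is concave in $y$ on $\{|y|\le\rho\}\times\{|y'|<\rho'\}$, and is less than $c$ on the connected set $\{|y|=\rho\}\times\{|y'|<\rho'\}$. From any point of the first set we can reach the second along a ray parallel to $Y$ on which $F_\alpha$ does not increase. So a neighborhood of $u$ meets only one path component of $\{F_\alpha<c\}$, a contradiction.
\end{proof}

\begin{lem}\label{noblowup}
Under the assumptions of Theorem \ref{main1}, a subsequence of $\{u_k\}$ converges in $C^1(S^2)$ to an $h$-sphere.
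\end{lem}

\begin{proof}
Pass to a subsequence whose energy measures converge, and let $Z$ be the finite set of atoms of mass at least $\epsilon_0$. By Lemma \ref{known}, we may assume that $u_k$ converges in $C^1_{loc}(S^2\setminus Z)$ to a smooth solution $u_\infty$ of \eqref{eq} on $S^2$. If $Z$ is empty, then $E(u_\infty)\ge\epsilon_0$ and we are done. Suppose that $Z\neq\emptyset$.\medskip

\emph{Step 1. Each $p\in Z$ carries an $h$-sphere.} Let $x_k$ maximize $|\nabla u_k|$ on a small closed disk about $p$, and put $r_k=|\nabla u_k(x_k)|^{-1}$. Then $x_k\to p$ and $r_k\to0$. In a conformal chart, a subsequence of $u_k(x_k+r_kz)$ converges in $C^1_{loc}(\C)$, and weakly in $W^{2,4}_{loc}$, to a nonconstant map $w$ of finite energy.

In particular $|\nabla u_k|\ge1/(2r_k)$ on a disk of radius comparable to $r_k$. So the integral in \eqref{bounds} is at least a fixed multiple of $|\log r_k|$, and $(\alpha_k-1)\log r_k\to0$. Applying this at every point of $Z$, we get
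\begin{equation}\label{weight}
(1+|\nabla u_k|^2)^{\alpha_k-1}\to1\quad\text{uniformly on }S^2.
\end{equation}
By \eqref{eqalpha}, $w$ solves \eqref{eq}. It extends to an $h$-sphere by Lemma \ref{known}(3).\medskip

\emph{Step 2. Either $Z$ has at least two points, or $u_\infty$ is nonconstant.} We use the balancing identity on $S^2$ (compare \cite{GZ2}). Let $p\in S^2\subset\R^3$ and vary $u_k$ by the conformal flow of $\nabla\langle x,p\rangle$. This leaves $V$ unchanged. Its effect on $E_{\alpha_k}$ is that of replacing $g_0$ by $e^{2\sigma_t}g_0$, with $\dot\sigma_0=\langle x,p\rangle$. Differentiating and dividing by $1-\alpha_k$, we find
\begin{equation}\label{balance}
\int_{S^2}\langle x,p\rangle\,\Omega_k(|\nabla u_k|^2)=0,\qquad\Omega_k(s)=\alpha_k\int_0^st(1+t)^{\alpha_k-2}dt.
\end{equation}
Suppose that $Z=\{p\}$ and that $u_\infty$ is constant. The integrand then tends to zero uniformly on the hemisphere opposite to $p$, and is nonnegative on the other one. Since $\Omega_k(s)\ge(s-1)/2$ and energy concentrates at $p$, its integral over a small disk about $p$ stays bounded away from zero. This contradicts \eqref{balance}.\medskip

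\emph{Step 3. Transplanting the negative directions.} Let $w$ be a sphere from Step 1. By Lemma \ref{unstable} there is a section $\xi$ with compact support in $\C$ and $\delta^2F(w)(\xi,\xi)<0$. Regard it as a map into $\R^K$, and put
$$\xi_k(z)=\xi\Big(\frac{z-x_k}{r_k}\Big),\qquad u_{k,t}=\Pi(u_k+t\xi_k),\qquad e=|\nabla u_{k,t}|^2.$$
Denoting derivatives in $t$ by dots, we have at $t=0$
$$\frac{d^2}{dt^2}E_{\alpha_k}(u_{k,t})=\frac{\alpha_k}2\int(1+e)^{\alpha_k-1}\ddot e+\frac{\alpha_k(\alpha_k-1)}2\int(1+e)^{\alpha_k-2}\dot e^{\,2}.$$
Since $\dot e^{\,2}\le4e|\nabla\dot u_{k,t}|^2$, the last term is $O(\alpha_k-1)$. The two-form $\ddot e\,d\mathrm{vol}$ and the integrand of $\frac{d^2}{dt^2}V(u_{k,t})$ are conformally invariant, and depend only on $u_k$, $\xi_k$ and their first derivatives. By \eqref{weight} and the $C^1$ convergence of the rescaled maps,
$$\frac{d^2}{dt^2}\Big|_{t=0}F_{\alpha_k}(u_{k,t})\to\delta^2F(w)(\xi,\xi)<0.$$
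Thus $u_k$ has a negative direction whose support shrinks to $p$. If $u_\infty$ is nonconstant, the same argument gives a negative direction supported in a fixed compact subset of $S^2\setminus Z$.

By Step 2, for large $k$ there are two negative directions with disjoint supports. This contradicts Lemma \ref{two}.
\end{proof}

\begin{lem}\label{limitsep}
The limit $u$ in Lemma \ref{noblowup} is separating.
\end{lem}

\begin{proof}
Write $F_k=F_{\alpha_k}$, $c_k=F_k(u_k)$ and $c=F(u)=G(u)$. We may assume that $u_k\to u$ in $\X$, so that $c_k\to c$. Take $\xi$ from Lemma \ref{unstable} and put $u^t=\Pi(u+t\xi)$. Since $G\le F$ with equality at $u$, the section $\xi$ is a descent field. Let $\rho>0$ be so small that $\frac{d^2}{dt^2}F(u^t)<0$ on $[-\rho,\rho]$. Then $F(u^{\pm\rho})<c$.

Suppose that $u^\rho$ and $u^{-\rho}$ are joined in $\{G<c\}$. By Lemma \ref{uniform} they are joined by a $C^\infty$-continuous path in $\{F<c\}$, and $F_k\to F$ uniformly on this path. Moreover $\Pi(u_k\pm\rho\xi)\to u^{\pm\rho}$ in $C^1$. So for large $k$ both points $\Pi(u_k\pm\rho\xi)$ belong to one path component $P$ of $\{F_k<c_k\}$. Also, for large $k$, the function $t\mapsto F_k(\Pi(u_k+t\xi))$ has negative second derivative on $[-\rho,\rho]$. In particular $u_k$ is not a local minimum.

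Fix such a $k$. If $v\in\X_{\alpha_k}$ is close enough to $u_k$, then $t\mapsto F_k(\Pi(v+t\xi))$ is concave on $[-\rho,\rho]$, and $\Pi(v\pm\rho\xi)\in P$. By concavity, this function does not increase as $t$ moves from $0$ to one of the two endpoints. Hence $F_k(v)<c_k$ implies $v\in P$. This is impossible, because $u_k$ is essential.
\end{proof}

\subsection{The branch points}

\begin{lem}\label{surgery}
Let $p$ be a true branch point of an $h$-sphere $u\in\X$, and let $\epsilon>0$. There is a path $u_s$ in $\X$, $0\le s\le1$, which agrees with $u$ outside an arbitrarily small disk about $p$, such that
$$u_0=u,\qquad G(u_s)\le G(u)+\epsilon,\qquad G(u_1)<G(u).$$
\end{lem}

\begin{proof}
Fix a coordinate ball of $N$ centered at $u(p)=0$, on which $\omega=d\beta$ with $\beta$ bounded. Let $D$ be a small round disk about $p$. For Lipschitz maps $v$ from $\overline D$ into this ball, put
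$$G_D(v)=\A(v)-\int_Dv^*\beta.$$

\emph{Step 1. An arc of self-intersection.} Choose $\zeta$ satisfying \eqref{expansion}. By the implicit function theorem in polar coordinates, $\Phi_\zeta$ vanishes along an arc $\sigma(r)=re^{i\theta(r)}$, where $r\theta'(r)\to0$ as $r\to0$, and $\nabla\Phi_\zeta\ne0$ along it for small $r>0$. Thus $u(\sigma(r))=u(\zeta\sigma(r))$, and the two sheets meet transversally there.

The map $re^{i\theta}\mapsto re^{i(\theta+\theta(r))}$ is bi-Lipschitz. Combining it with a piecewise linear change of the angle and a dilation, we obtain an oriented bi-Lipschitz chart $\{x^2+y^2<9\}$ about $p$, compactly contained in $D$, in which the two arcs are the two halves of the $x$-axis. In this chart,
$$u(x,0)=u(-x,0).$$

\emph{Step 2. A better competitor.} Let $L=\{|x|+|y|\le1\}$. On the part of $[-1,1]\times[-2,2]$ outside $L$, define
$$T(x,y)=\Big(x,\ \operatorname{sgn}(y)\,\frac{2(|y|-1+|x|)}{1+|x|}\Big),$$
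and let $T$ be the identity outside this rectangle. Then $T$ maps the complement of $L$ homeomorphically onto the complement of the slit $[-1,1]\times\{0\}$. Put
$$\hat u=u\circ T\ \text{ outside }L,\qquad\hat u(x,y)=u(1-|y|,0)\ \text{ on }L.$$
The two definitions match on $\partial L$ by Step 1, so $\hat u$ is Lipschitz. It has rank at most one on $L$. Hence $\A(\hat u|_D)=\A(u|_D)$ and $G_D(\hat u)=G_D(u)$.

Let $D_\pm$ be the upper half-disks of small radius $\delta$ about $(\pm\frac12,0)$, and put
$$O=T^{-1}(D_+)\cup T^{-1}(D_-)\cup\big(L\cap\{|y-\tfrac12|<\delta\}\big).$$
This set is open, and $\hat u(\partial O)$ does not contain the point $y_0=u(\frac12,0)$. The smooth surfaces $u(D_\pm)$ have mean curvature $h$. They share a boundary arc $\Gamma$ through $y_0$, and induce opposite orientations on it. By transversality, their outer conormals satisfy $n_++n_-\ne0$ along $\Gamma$.

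Let $X$ be a vector field on $N$ supported near $y_0$, and apply its flow to $\hat u$ on $O$ only. In the first variation of $G_D$, the interior terms vanish by \eqref{eq}, and the two boundary terms coming from $\beta$ cancel. What remains is $\int_\Gamma\langle X,n_++n_-\rangle$, which is negative for a suitable $X$. We obtain a Lipschitz map $v$ on $\overline D$ with
$$v=u\ \text{ on }\partial D,\qquad G_D(v)<G_D(u),\qquad\A(v)\le2\A(u|_D).$$

\emph{Step 3. The path.} Identify $D$ with the unit disk. For $f=u|_D$ or $f=v$, define in the coordinate ball
$$f^s(z)=sf(z/s)\ \text{ for }|z|<s,\qquad f^s(z)=|z|\,u(z/|z|)\ \text{ for }s\le|z|\le1.$$
This path is continuous in $C^0\cap W^{1,2}$, and joins $f$ to the cone over $u|_{\partial D}$. We go from $u|_D$ to the cone and then from the cone to $v$. Along the way,
$$|G_D|\le C\Big(\A(u|_D)+\sup_D|u|\cdot\operatorname{Length}(u|_{\partial D})\Big),$$
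which is less than $\epsilon/2$ if $D$ is small. Extend the path by $u$ outside $D$. Since $G-G_D$ is constant along it, the lemma follows.
\end{proof}

\begin{lem}\label{immersed}
A separating $h$-sphere has no branch points.
\end{lem}

\begin{proof}
Let $u$ be separating, and put $c=G(u)$.\medskip

\emph{Step 1. There is no true branch point.} Take a descent field $\xi$, and a small $\rho$ such that $G(\Pi(u+t\xi))<c$ for $0<|t|\le\rho$. Choose $\epsilon>0$ with $G(\Pi(u\pm\rho\xi))<c-\epsilon$. If there were a true branch point, we could apply Lemma \ref{surgery} in a disk disjoint from the support of $\xi$. Then
$$G(\Pi(u_s+t\xi))-c=\big[G(u_s)-c\big]+\big[G(\Pi(u+t\xi))-c\big].$$
This is negative on the three sides $\{t=-\rho\}$, $\{s=1\}$ and $\{t=\rho\}$ of the rectangle $[0,1]\times[-\rho,\rho]$. So $\Pi(u-\rho\xi)$ is joined to $\Pi(u+\rho\xi)$ in $\{G<c\}$, contradicting Lemma \ref{indexone}.\medskip

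\emph{Step 2. The map factors through an immersion} (compare \cite{GOR}). By Step 1 and Lemma \ref{normal}, near a branch point $f$ is a function of $w^q$. So the image of a small disk is a $C^1$ graph. This graph solves the prescribed mean curvature equation outside one point, hence weakly everywhere, and so it is smooth. Thus each point of $S^2$ determines a germ of an oriented embedded surface of mean curvature $h$.

The space of all such germs is locally a Riemann surface, and it is Hausdorff by unique continuation. The map from $S^2$ into this space is holomorphic and nonconstant. Its image is open and compact, hence a closed Riemann surface, necessarily of genus zero. Therefore $u=v\circ\varphi$, where $v$ is an $h$-sphere without branch points and $\varphi$ is a rational map of degree $d\ge1$.\medskip

\emph{Step 3. The degree is one.} Suppose that $d\ge2$. By Lemma \ref{unstable} for $v$, there is a function $\psi$ with $Q(\psi)<0$ which vanishes near $0$, $\infty$ and the critical values of $\varphi$. Put $v^t=\Pi(v+t\psi\nu)$, and let $\gamma(t)$ be the change of $\A-V$ along this deformation. For small $\rho$ we have $\gamma(t)<0$ when $0<|t|\le\rho$. The section $(\psi\nu)\circ\varphi$ is a descent field for $u$, and $G(v^t\circ\varphi)=c+d\,\gamma(t)$.

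The space of rational maps of degree $d$ is path connected, and $G(v^t\circ\varphi)$ does not change when $\varphi$ moves in it. Move $\varphi$ to $\varphi_\delta(z)=z^{d-1}+\delta/z$. On the circle $|z|=\delta^{1/d}$ we have $|\varphi_\delta|\le2\delta^{1-1/d}$, so $\psi\circ\varphi_\delta$ vanishes near this circle if $\delta$ is small. Counting poles, we see that $\varphi_\delta$ covers the support of $\psi$ once from the inside of the circle and $d-1$ times from the outside. The map equal to $v^{t_1}\circ\varphi_\delta$ inside and to $v^{t_2}\circ\varphi_\delta$ outside therefore has
$$G=c+\gamma(t_1)+(d-1)\gamma(t_2).$$
We change first $t_1$ and then $t_2$ from $-\rho$ to $\rho$, and finally move $\varphi_\delta$ back to $\varphi$. This joins $v^{-\rho}\circ\varphi$ to $v^\rho\circ\varphi$ in $\{G<c\}$, again contradicting Lemma \ref{indexone}. Hence $d=1$.
\end{proof}

\noindent{\bf The proof of Theorem \ref{main1}.} By Lemmas \ref{noblowup} and \ref{limitsep}, a subsequence converges in $C^1$ to a separating $h$-sphere. It is an immersion by Lemma \ref{immersed}, and has index one by Lemma \ref{indexone}.\qed

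\section{The Proof of Theorem \ref{main2}}

Part (1) is the case $h=H$ of part (2), so we prove (2). Choose $\bar\lambda\in(1,2)$ such that $\kappa(h/\lambda)>0$ for all $\lambda\in(0,\bar\lambda)$. The functionals
$$G^\lambda=\lambda\A-V,\qquad F^\lambda_\alpha=\lambda E_\alpha-V$$
are $\lambda$ times those of Section 2 for the function $h/\lambda$. Let $\Lambda$ be the set of $\lambda\in(0,\bar\lambda)$ for which there is a separating immersion of mean curvature $h/\lambda$. We will show that $\Lambda=(0,\bar\lambda)$.

We say that $\lambda$ \emph{has a barrier} if there are smooth points $a,b$ in one path component of $\X$, and a number $\ell>\max\{G^\lambda(a),G^\lambda(b)\}$, such that every path from $a$ to $b$ meets $\{G^\lambda\ge\ell\}$. By the definition of a separating immersion, every $\lambda\in\Lambda$ has a barrier.

\begin{lem}\label{start}
Every sufficiently small $\lambda>0$ has a barrier.
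\end{lem}

\begin{proof}
Let $U:B^3\to N$ be smooth, with boundary value $u$. Its local degree is an integer-valued $BV$ function $f$ on $N$, with total variation at most $\A(u)$, and $\int U^*\omega=\int_Nf\omega$. Let $j$ be an integer median of $f$. The Sobolev--Poincar\'e inequality gives
$$\int_N|f-j|\le\int_N|f-j|^{3/2}\le C\A(u)^{3/2}.$$
By density, $\dist(V,m\mathbb Z)\le C\A^{3/2}$ on $\X$.

Let $a$ be a constant map with $V(a)=0$, and let $b$ be obtained from it by inflating a small geodesic sphere, oriented so that $V(b)>0$. For small $\lambda$ we have $G^\lambda(b)<0$. Choose $A_0>0$ with $CA_0^{3/2}<m/3$ and $CA_0^{1/2}<\lambda/2$. Along a path starting at $a$, as long as $\A\le A_0$, continuity gives $|V|\le C\A^{3/2}$ and hence $G^\lambda\ge\lambda\A/2$. So a path from $a$ to $b$ must reach $\A=A_0$, and we may take $\ell=\lambda A_0/2$.
\end{proof}

\begin{lem}\label{open}
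If $\lambda_0\in(0,\bar\lambda)$ has a barrier, then almost every $\lambda$ in some interval $J=(\lambda_0,\lambda_0+\epsilon)$ belongs to $\Lambda$.
\end{lem}

\begin{proof}
Let $a,b,\ell$ be as in the definition. By Lemma \ref{uniform}(2) we may assume that $\lambda_0E-V<\ell$ at $a$ and $b$. Put
$$\alpha_k(\lambda)=1+e^{k(\lambda-3)}.$$
If $\epsilon$ is small and $k$ is large, then $J\subset(0,\bar\lambda)$, and $F^\lambda_{\alpha_k(\lambda)}<\ell$ at $a$ and $b$ for all $\lambda\in J$. Let $c_k(\lambda)$ be the infimum, over paths from $a$ to $b$ in $\X_{\alpha_k(\lambda)}$, of the maximum of $F^\lambda_{\alpha_k(\lambda)}$. Since this functional is at least $G^{\lambda_0}$, we have $c_k(\lambda)\ge\ell$.

The functions $c_k$ are nondecreasing, and a fixed smooth path bounds them uniformly from above. By Fatou's lemma, $\liminf_kc_k'(\lambda)<\infty$ for almost every $\lambda\in J$. Fix such a $\lambda$, a number $M$, and a subsequence along which $c_k'(\lambda)<M$. Fix a large $k$ in this subsequence, and write
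$$\alpha=\alpha_k(\lambda),\qquad I=F_\alpha^\lambda,\qquad c=c_k(\lambda).$$
Define
$$\mathcal D(u)=E_\alpha(u)+\frac{\lambda k(\alpha-1)}2\int_{S^2}(1+|\nabla u|^2)^\alpha\log(1+|\nabla u|^2).$$
The set $S_0=\{\mathcal D\le M+1\}$ is closed in $\X_\alpha$, by Fatou's lemma. Let $\mathcal K$ be the set of critical points of $I$ in $S_0\cap\{I=c\}$. It is compact by Lemma \ref{known}(1).\medskip

\emph{Step 1. For every open set $\mathcal U\supset\mathcal K$, there is a path from $a$ to $b$ in $\{I<c\}\cup\mathcal U$.}

The integrand of $\mu E_{\alpha_k(\mu)}(u)$ is convex in $\mu$, and its derivative at $\mu=\lambda$ is the integrand of $\mathcal D(u)$. For small $\delta>0$, an almost optimal path for $c_k(\lambda+\delta)$ therefore satisfies
\begin{equation}\label{path}
I+\delta\mathcal D\le F^{\lambda+\delta}_{\alpha_k(\lambda+\delta)}\le c+(M+1)\delta.
\end{equation}
In particular, its points with $I\ge c$ lie in $S_0$.

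Choose $\rho\in(0,1)$ so that $\mathcal U$ contains the $2\rho$-neighborhood of $\mathcal K$. Let $S$ be the closed set obtained by removing from $S_0$ the open $\rho$-neighborhood of $\mathcal K$. By Lemma \ref{known}(1), there is $\sigma\in(0,\rho)$ such that $\|dI\|\ge\sigma$ on
$$\mathcal T_\sigma=\{\dist(\cdot,S)\le\sigma,\ |I-c|\le\sigma\}.$$
We may assume that $a,b\notin\mathcal T_\sigma$. Cutting off a pseudo-gradient field, we get a locally Lipschitz vector field $Y$ of norm at most one, supported in $\mathcal T_\sigma$, with $dI(Y)\le0$ everywhere and $dI(Y)\le-\sigma/4$ on $\mathcal T_{\sigma/2}$.

Apply its flow for time $\sigma/2$ to a path satisfying \eqref{path} with $(M+1)\delta<\sigma^2/8$. The points of the path that lie in $S$ or in $\{I<c\}$ end in $\{I<c\}$. The others start within distance $\rho$ of $\mathcal K$, and so end in $\mathcal U$.\medskip

\emph{Step 2. The set $\mathcal K$ contains a nonconstant essential critical point.}

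Let $\mathcal K_0$ and $\mathcal K_1$ be the sets of constant and nonconstant points of $\mathcal K$. Both are compact, by Lemma \ref{known}(2). Near a point $z\in\mathcal K_0$ we have
$$I(u)-c\ge\big(\lambda-C\|u-z\|_{C^0}\big)E(u)\ge0.$$
So $\mathcal K_0$ has an open neighborhood $\mathcal U_0$ disjoint from $\{I<c\}$.

Suppose that no point of $\mathcal K_1$ is essential. Then for each $z\in\mathcal K_1$, all small neighborhoods of $z$ meet exactly one path component $P(z)$ of $\{I<c\}$. The map $z\mapsto P(z)$ is locally constant, so it takes finitely many values $P_1,\dots,P_n$. We can choose open neighborhoods $\mathcal U_i$ of the compact sets $\{z:P(z)=P_i\}$ with $\mathcal U_i\cap\{I<c\}\subset P_i$, and arrange that $\mathcal U_0,\dots,\mathcal U_n$ are pairwise disjoint.

Let $\mathcal U$ be their union. Distinct path components of $\{I<c\}$ are then still not joined in $\{I<c\}\cup\mathcal U$. But $a$ and $b$ lie in distinct components, by the definition of $c$. This contradicts Step 1.\medskip

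For each large $k$ in the subsequence we now have a nonconstant essential critical point $u_k$ with $\mathcal D(u_k)\le M+1$. Because of the factor $k$ in $\mathcal D$, these maps satisfy \eqref{bounds}. Theorem \ref{main1} and Lemma \ref{limitsep}, applied to $h/\lambda$, show that $\lambda\in\Lambda$.
\end{proof}

\begin{lem}\label{closed}
An immersed sphere of mean curvature $h/\lambda$ and index one has area at most $8\pi/\kappa(h/\lambda)$. The set $\Lambda$ is closed in $(0,\bar\lambda)$.
\end{lem}

\begin{proof}
By Hersch's lemma \cite{He}, there is a conformal diffeomorphism from the immersed sphere onto $S^2\subset\R^3$ whose three components are orthogonal to the first Jacobi eigenfunction. As the index is one, $Q$ is nonnegative on each component. Adding the three inequalities gives $\int W\le8\pi$, and the area bound follows from \eqref{W}.

Now let $\lambda_j\in\Lambda$ converge to $\lambda\in(0,\bar\lambda)$, and let $u_j$ be corresponding separating immersions. They have index one by Lemma \ref{indexone}. Their areas and their mean curvatures in $\R^K$ are therefore bounded. By the monotonicity formula, the area of $u_j$ in any ball of radius $r$ is at most $Cr^2$, and its total area is at least $1/C$.

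We claim that the second fundamental forms $A_j$ are uniformly bounded. If not, pass to a subsequence and rescale about a point $x_j$ where $|A_j|$ is largest. In the limit we get a complete, oriented, nonflat minimal surface immersed in $\R^3$, and such a surface is unstable \cite{FS}. Hence $u_j$ has a negative direction supported in the preimage of a ball about $u_j(x_j)$ whose radius tends to zero.

On the other hand, let $\psi_j$ be the logarithmic cutoff that vanishes on the preimage of $B_{r^2}(u_j(x_j))$ and equals $1$ outside the preimage of $B_r(u_j(x_j))$. By \eqref{W},
$$Q(\psi_j)\le\frac{C}{|\log r|}-\kappa(h/\lambda_j)\Big(\frac1C-Cr^2\Big)<0$$
for a small $r$ independent of $j$. For large $j$ these two negative directions have disjoint supports, which is impossible. The claim follows.

Given the bounds on area and curvature, elliptic estimates show that a subsequence converges smoothly, after orientation preserving reparametrizations, to an immersion $u:S^2\to N$ of mean curvature $h/\lambda$. We may assume that it converges in $\X$.

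It remains to show that $u$ is separating. By \eqref{W}, the unit normals $\nu_j$ and $\nu$ are descent fields. By smooth convergence there is $\rho_0>0$ such that, for large $j$,
$$G^{\lambda_j}(\Pi(u_j+t\nu_j))<G^{\lambda_j}(u_j)\qquad\text{for }0<|t|\le\rho_0.$$
By Lemma \ref{indexone}, for every $\rho\in(0,\rho_0]$ the points $\Pi(u_j\pm\rho\nu_j)$ are not joined in $\{G^{\lambda_j}<G^{\lambda_j}(u_j)\}$. Suppose that $\Pi(u\pm\rho\nu)$ were joined by a path in $\{G^\lambda<G^\lambda(u)\}$. Then $G^{\lambda_j}\to G^\lambda$ uniformly on this path, and by adding short arcs at its ends we would obtain such a joining for large $j$. Hence $u$ is separating, and $\lambda\in\Lambda$.
\end{proof}

\noindent{\bf The proof of Theorem \ref{main2}.} By Lemmas \ref{open} and \ref{closed}, if $\lambda_0$ has a barrier, then $\Lambda$ contains an interval $[\lambda_0,\lambda_0+\epsilon)$. By Lemma \ref{start}, $\Lambda$ therefore contains all small $\lambda>0$. Let $(0,\lambda_*)$ be the largest interval of this form contained in $\Lambda$. If $\lambda_*<\bar\lambda$, then $\lambda_*\in\Lambda$ by Lemma \ref{closed}. So $\lambda_*$ has a barrier, and the interval can be extended, a contradiction. Thus $\Lambda=(0,\bar\lambda)$, and in particular there is a separating immersion of mean curvature $h$. Its index and its area bound are given by Lemmas \ref{indexone} and \ref{closed}.\qed

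\end{document}
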